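# Entangled XOR Proof Systems Capture Polynomial Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** A verifier who questions entangled provers may have very little information with which to keep them honest. The extreme case is an *XOR proof system*, where two provers return one bit each and only the parity of the two bits matters. With entangled provers, these systems were known to lie between NP and PSPACE. We determine their power when the gap between completeness and soundness is inverse polynomial. Using α-vectors like those for one-sided stochastic games, we

1. show that the sum-check game remains sound when a strategy is replaced by beliefs that only approximately fit together,
2. derive a robust exact-cover problem that is hard for PSPACE,
3. prove that $\oplus\mathrm{MIP}^*=\mathrm{PSPACE}$, with completeness $15/16$ attained without entanglement,
4. prove that shared EPR pairs and one qutrit from a single prover also suffice for PSPACE, and
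5. prove that $\mathrm{DIP}(1,2)=\mathrm{PSPACE}$, answering a question of Gutoski and Wu.

The power of XOR systems with a constant gap remains open.

## 1. Introduction

Interactive proofs model a computationally limited verifier who questions powerful but untrusted provers. When two provers cannot communicate, the verifier can compare their answers. What the comparison achieves depends on the correlations available to the provers, and quantum entanglement changes it dramatically [13].

XOR proof systems are the simplest setting in which this change appears. Their underlying games include the CHSH game. With classical provers they capture NEXP [5, 9]. With entangled provers, the optimal strategy is described by a semidefinite program [23], which places the resulting class $\oplus\mathrm{MIP}^*$ inside EXP [5]. This was later improved to PSPACE [24, 12]. The best published lower bound that we know of is NP [4]. The exact power of the class has been open since its introduction in 2004.

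The difficulty is that an XOR verifier sees only pairwise correlations. Classical soundness proofs decode the answers into a written proof, and entangled strategies need not encode one. The known protocols for PSPACE that resist entanglement use long answers and more complicated tests.

We avoid decoding by an argument that resembles the method that Horák, Bošanský, Kovařík and Kiekintveld [10] developed for one-sided partially observable stochastic games. There, a guarantee is an *α-vector*, a linear function of the belief about a hidden state. Such guarantees compose stage by stage. They are also Lipschitz continuous, so one belief can be exchanged for another at a price proportional to their distance.

We apply our argument to the sum-check protocol. From an entangled strategy we extract only a belief for each stage, and consecutive beliefs need not agree. The α-vectors show that the total disagreement is large on a false statement, and an XOR test detects it.

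Our main contribution is the equality $\oplus\mathrm{MIP}^*=\mathrm{PSPACE}$ for inverse-polynomial gaps (Theorem 1). The verifier is very simple: it accepts when equal questions get equal answers and different questions get different answers. The same construction gives a proof system whose only message is one qutrit (Theorem 2), and a three-message refereed game for PSPACE (Theorem 3).

```
claim game      alpha-vectors      exact cover       XOR systems     (Theorem 1)
(Section 4) --> (Section 5)   -->  (Section 6)  -->  one qutrit      (Theorem 2)
                                                     refereed games  (Theorem 3)
```
*Figure 1: Dependencies between the results.*

We discuss earlier work in Section 2 and recall the proof systems in Section 3. We then describe the sum-check protocol as a game (Section 4), bound its value (Section 5), and express consistency of beliefs as a covering problem (Section 6). Sections 7 and 8 prove the three theorems. Two routine proofs are deferred to the appendix.

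## 2. Related Work

**XOR systems.** Cleve, Høyer, Toner and Watrous [5] introduced the class. Wehner [24] simulated it by two-message quantum interactive proofs, and Jain, Upadhyay and Watrous [12] placed those in PSPACE. The NP lower bound is due to Cleve, Gavinsky and Jain [4] and holds with a constant gap. Cleve, Culf and Taller [3] give a recent account, in which PSPACE appears as an upper bound.

The closest earlier lower bound is that of Ito, Kobayashi and Matsumoto [11]. They gave a two-prover protocol for PSPACE that is sound against no-signalling provers, also by comparing the distributions that arise in different rounds. Their answers have polynomial length. We need constraints on only polynomially many bits each, since these can be tested through pairwise correlations. Our test is a version of the graph-colouring game of [5].

**Two-message quantum proofs.** Liu [17] recently showed that two messages suffice for quantum interactive proofs, that is, $\mathrm{QIP}(2)=\mathrm{PSPACE}$. Theorems 1 and 2 each imply this equality, and we claim no priority for it. They concern restricted two-message systems, so the equality alone implies neither of them. We do not use Liu's result. We have not compared the constructions, and they may share ingredients.

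Kobayashi, Le Gall and Nishimura [15] introduced the class qq-QAM, in which the verifier only sends halves of EPR pairs. Our protocol for Theorem 2 adapts their test of whether a channel can output the totally mixed state. When the verifier sends classical random bits instead, a reply of logarithmic length gives only BQP [1].

**Competing provers.** Gutoski and Wu [8] point out that it is not known whether $\mathrm{DIP}(1,2)$ contains PSPACE. The quantum analogue was proved by Gutoski and Watrous [7], whose distinguishing game we reuse.

**Stochastic games.** The use of α-vectors goes back to Smallwood and Sondik [22], and the description of strategies by flows to Manne [19]. Our argument shares with [10] the combination of justified value functions, stagewise composition and a Lipschitz price for changing the belief.

## 3. Interactive Proof Systems

Throughout, $w$ is the input and $n$ is its length. A proof system has *completeness* $c$ and *soundness* $s$ if its optimal acceptance probability is at least $c(n)$ on members of the language and at most $s(n)$ on other inputs. Unless we say otherwise, $c$ and $s$ are polynomial-time computable and $c-s\ge 1/\mathrm{poly}(n)$.

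**Definition 3.1 (XOR proof system).** A polynomial-time verifier draws questions $(y,y')$, sends one to each of two provers, and receives bits $a_1,a_2$. It accepts if $a_1\oplus a_2=h(w,y,y')$, where $h$ is polynomial-time computable. The provers may share any quantum state but cannot communicate. The class of languages with such a system is $\oplus\mathrm{MIP}^*$.

Let the provers measure $\pm1$-valued observables $A_y$ and $B_{y'}$ on a state $\psi$. Then $\mathbf u_y=A_y\psi$ and $\mathbf v_{y'}=B_{y'}\psi$ are unit vectors, and

$$\mathbb E\,(-1)^{a_1\oplus a_2}=\langle \mathbf u_y,\mathbf v_{y'}\rangle, \tag{1}$$

where $\langle\cdot,\cdot\rangle$ denotes the real part of the inner product. This is the easy direction of Tsirelson's theorem [23].

We also consider two other models.

- In an *EPR system*, the verifier and one prover share polynomially many EPR pairs, and the prover sends one quantum message. With bounded error, this defines qq-QAM.
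- In a $\mathrm{DIP}(1,2)$ *system*, a yes-prover sends one private message to a classical verifier. The verifier then sends one question to a no-prover, receives an answer and decides. The yes-prover maximizes the acceptance probability and the no-prover minimizes it.

We use the following known results.

**Proposition 3.2.**

(a) Every XOR verifier is simulated by a two-message quantum verifier with the same optimal acceptance probability [24].

(b) Every language with a quantum interactive proof of inverse-polynomial gap is in PSPACE [14, 16].

(c) If a quantum interactive proof with at most three messages has optimal acceptance probability $\omega$, then the optimal probability that $N$ parallel copies all accept is $\omega^N$ [16].

(d) $\mathrm{DIP}(1,2)\subseteq\mathrm{PSPACE}$ [8].

## 4. Game Model: The Claim Game

We now recall the protocol of [18, 20] in the form given by Shen [21]. We need polynomials of constant degree over a field of polynomial size, so that the prover has only polynomially many actions.

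Fix $L\in\mathrm{PSPACE}$. The input $w$ reduces in polynomial time to a formula

$$\Phi=\mathsf Q_1x_1\cdots\mathsf Q_mx_m\,\varphi$$

that is true exactly when $w\in L$. We may assume that $\varphi$ is in conjunctive normal form and that each variable occurs at most three times. To arrange this, replace the occurrences of a variable by fresh copies, join the variable and its copies in a cycle of implications, and quantify the copies existentially and innermost. Adding unused variables makes $m$ a fixed polynomial in $n$.

Let $D=m(m+1)$, let $q$ be the least power of two with $q\ge 6D$, and let $\mathbb F$ be the field with $q$ elements. Read the literals $x_i$ and $\neg x_i$ as the polynomials $x_i$ and $1-x_i$, and put

$$f_0=\prod_{\text{clauses}}\Big(1-\prod_{\text{literals }\lambda\text{ of the clause}}(1-\lambda)\Big).$$

We transform $f_0$ in $D$ steps. For $j=m,\dots,1$, we first linearize each of $x_1,\dots,x_m$ and then apply the quantifier $\mathsf Q_j$ to $x_j$. If step $t$ acts on the variable with index $i=i(t)$, then

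$$f_t(x)=g_t\big(x_i,\ f_{t-1}(x[i\leftarrow0]),\ f_{t-1}(x[i\leftarrow1])\big).$$

Here $g_t(z,v_0,v_1)$ is $(1-z)v_0+zv_1$ for a linearization, $v_0v_1$ for $\forall$, and $v_0+v_1-v_0v_1$ for $\exists$. We regard every $f_t$ as a polynomial in all $m$ variables.

**Lemma 4.1.** *Every $f_t$ has degree at most three in each variable. The polynomial $f_D$ is the constant $1$ if $w\in L$, and the constant $0$ otherwise.*

Let $P$ be the set of the $q^4$ univariate polynomials of degree at most three. Let $\ell_t(x)$ be the line through $x\in\mathbb F^m$ in coordinate direction $i(t)$. For $p\in P$, define

$$\mathrm{up}_t(x,p)=g_t\big(x_{i(t)},p(0),p(1)\big),\qquad \mathrm{down}_t(x,p)=p\big(x_{i(t)}\big).$$

The *true polynomial* of the line $\ell_t(x)$ at stage $t$ is the restriction of $f_{t-1}$ to that line. For this polynomial,

$$\mathrm{up}_t(x,p)=f_t(x),\qquad \mathrm{down}_t(x,p)=f_{t-1}(x). \tag{2}$$

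**Definition 4.2 (Claim game).** The stages count down from $D$ to $0$. A state at stage $t$ is a *claim* $(x,v)\in\mathbb F^m\times\mathbb F$, which is *true* if $f_t(x)=v$. For $t\ge1$, the prover chooses $p\in P$ with $\mathrm{up}_t(x,p)=v$. A point $x'$ is drawn uniformly from $\ell_t(x)$, and the next claim is $(x',\mathrm{down}_t(x',p))$. The prover wins if the claim at stage $0$ is true.

## 5. Value of the Claim Game

A *belief* is a non-negative vector $b$ indexed by claims. We do not require its entries to sum to one. An *α-vector* assigns a number in $[0,1]$ to each claim and is extended linearly to beliefs. In particular,

$$|\alpha(b)-\alpha(b')|\le\|b-b'\|_1. \tag{3}$$

For $0\le t\le D$, define

$$\alpha_t(x,v)=\begin{cases}1&\text{if }v=f_t(x),\\ 3t/q&\text{otherwise.}\end{cases}$$

The next lemma is the usual soundness step of the protocol. In the language of [10], it says that these vectors form a justified upper bound on the value.

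**Lemma 5.1.** *For $1\le t\le D$, $x\in\mathbb F^m$ and $p\in P$,*

$$\mathbb E_{x'\in\ell_t(x)}\ \alpha_{t-1}\big(x',\mathrm{down}_t(x',p)\big)\le\alpha_t\big(x,\mathrm{up}_t(x,p)\big).$$

*Proof.* If $\mathrm{up}_t(x,p)=f_t(x)$, the right side is $1$. Otherwise $p$ is not the true polynomial, by (2), so the two agree in at most three points. The next claim is then true with probability at most $3/q$, and the left side is at most $3/q+3(t-1)/q$. ∎

### 5.1. Composing Stages

We now let the stages be played independently of one another.

**Definition 5.2 (Weighting).** A *weighting* $X$ assigns a number $X(t,\ell,p)\ge0$ to each stage $1\le t\le D$, each line $\ell$ in direction $i(t)$ and each $p\in P$. Its *entry belief* and *exit belief* for stage $t$ are

$$b_t(x,v)=q^{-m}\!\!\sum_{p:\ \mathrm{up}_t(x,p)=v}\!\! X(t,\ell_t(x),p),\qquad b'_{t-1}(x,v)=q^{-m}\!\!\sum_{p:\ \mathrm{down}_t(x,p)=v}\!\! X(t,\ell_t(x),p).$$

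In an actual play, the belief $b'_t$ left by stage $t+1$ would equal the belief $b_t$ entering stage $t$. A weighting can violate this, but its gain is bounded by the size of the violation.

**Lemma 5.3.** *Every weighting satisfies*

$$\alpha_0(b'_0)\le\alpha_D(b_D)+\sum_{t=1}^{D-1}\|b_t-b'_t\|_1 .$$

*Proof.* Multiply the inequality of Lemma 5.1 by $q^{-m}X(t,\ell_t(x),p)\ge0$ and sum over $x$ and $p$. The right side becomes $\alpha_t(b_t)$. The weight is constant along each line, so the left side becomes $\alpha_{t-1}(b'_{t-1})$. Thus $\alpha_{t-1}(b'_{t-1})\le\alpha_t(b_t)$ for $1\le t\le D$.

For $1\le t<D$, inequality (3) gives $\alpha_t(b_t)\le\alpha_t(b'_t)+\|b_t-b'_t\|_1$. Chaining these inequalities proves the lemma. ∎

## 6. Exact Cover Systems

We next express agreement of beliefs by constraints of a single kind.

**Definition 6.1 (Cover system).** A *cover system* consists of a finite set of *variables* and a list of *cells*, each of which is a set of variables. For an assignment $X\ge0$, put

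$$e_X(C)=\sum_{y\in C}X_y-1,\qquad \mathrm{Err}(X)=\sum_C|e_X(C)|.$$

An *exact cover* is a $\{0,1\}$-valued assignment with $\mathrm{Err}(X)=0$.

Take the triples $(t,\ell,p)$ as variables, so that assignments are weightings. For each $x\in\mathbb F^m$, list the cells

$$\begin{aligned}
N(t,x)&=\{(t,\ell_t(x),p):p\in P\} &&(1\le t\le D),\\
M(t,x,v)&=\{(t,\ell_t(x),p):\mathrm{up}_t(x,p)\ne v\}\\
&\quad\cup\{(t+1,\ell_{t+1}(x),p):\mathrm{down}_{t+1}(x,p)=v\} &&(1\le t<D,\ v\in\mathbb F),\\
A(x)&=\{(1,\ell_1(x),p):\mathrm{down}_1(x,p)=f_0(x)\},\\
B(x)&=\{(D,\ell_D(x),p):\mathrm{up}_D(x,p)\ne0\}.
\end{aligned}$$

**Lemma 6.2.** *If $w\in L$, this system has an exact cover. If $w\notin L$, every $X\ge0$ satisfies $\mathrm{Err}(X)\ge q^{m-1}/2$.*

*Proof.* Let $w\in L$, and give weight one exactly to the true polynomials. By (2) and Lemma 4.1, each cell $N$, $A$ and $B$ contains one of them. The cell $M(t,x,v)$ contains the true polynomial of stage $t$ when $v\ne f_t(x)$, and that of stage $t+1$ when $v=f_t(x)$. So it also contains exactly one.

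Now let $w\notin L$, so that $f_D=0$. Put $\theta=3D/q\le1/2$. The definitions give

$$\begin{aligned}
q^m\,(b'_t-b_t)(x,v)&=e_X(M(t,x,v))-e_X(N(t,x))\qquad(1\le t<D),\\
\alpha_0(b'_0)&=1+q^{-m}\sum_x e_X(A(x)),\\
\alpha_D(b_D)&=\theta+q^{-m}\sum_x\big[e_X(N(D,x))-(1-\theta)\,e_X(B(x))\big].
\end{aligned}$$

Substitute these into Lemma 5.3 and apply the triangle inequality. Each cell $N(t,x)$ is counted at most $q$ times, and every other cell at most once. Hence $1-\theta\le q^{-m}\cdot q\cdot\mathrm{Err}(X)$. ∎

For the protocols, we bring the system into a normal form.

**Proposition 6.3.** *For each $L\in\mathrm{PSPACE}$ there are functions $k=k(n)\le\mathrm{poly}(n)$ and $\eta=1/\mathrm{poly}(n)$, and for each $w$ a cover system with cells indexed by $\{0,1\}^k$, such that:*

1. *Half of the cells have two variables and half have three. Every variable lies in some cell.*
2. *Each occurrence of a variable in a cell has a **port** in $\{1,2,3\}$. The ports within a cell are distinct, and so are the ports of the occurrences of any one variable.*
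3. *Variables have names of polynomial length. Given $w$, one can in polynomial time recognize these names, list the variables and ports of a cell, and list the cells and ports of a variable.*
4. *If $w\in L$, there is an exact cover.*
5. *If $w\notin L$, every $X\ge0$ satisfies $\mathbb E_C|e_X(C)|\ge\eta$, where $C$ is a uniformly random cell.*

The proof shortens the cells by introducing partial sums, splits each variable into a chain of copies, and pads the result. From here on we use only this normal form.

## 7. XOR Proof Systems for PSPACE

Add a new question $\top$, which stands for the value one. For a cell $C$, let $Q_C=C$ if $|C|=2$, and $Q_C=C\cup\{\top\}$ if $|C|=3$. Under an exact cover, exactly half of the elements of $Q_C$ have value one. The verifier tests this balance.

> **Algorithm 1: The XOR verifier**
>
> 1. Draw a uniformly random cell $C$ and a uniformly random $y\in Q_C$.
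> 2. With probability $1/2$, set $y'=y$. Otherwise draw $y'\in Q_C$ uniformly and independently of $y$.
> 3. Send $y$ and $y'$ to the provers, and receive $a_1$ and $a_2$.
> 4. If $y=y'$, accept when $a_1=a_2$. If $y\ne y'$, accept when $a_1\ne a_2$.

Since $|Q_C|\in\{2,4\}$, fair coins implement these choices exactly.

For families of unit vectors $\mathbf u,\mathbf v$, let $\mathrm{val}(\mathbf u,\mathbf v)$ be the acceptance probability computed from the correlations (1). Let $\bar{\mathbf u}_C$ and $\bar{\mathbf v}_C$ be the averages of the vectors over $Q_C$.

**Lemma 7.1.** *All families of unit vectors satisfy*

$$\mathrm{val}(\mathbf u,\mathbf v)\le\frac{15}{16}-\frac18\,\mathbb E_C\big[\|\bar{\mathbf u}_C\|^2+\|\bar{\mathbf v}_C\|^2\big].$$

*Equality holds when $\mathbf u=\mathbf v$.*

*Proof.* Fix $C$ and drop it from the notation. Put $\kappa=|Q|$ and $\mu=\frac1\kappa\sum_{y\in Q}\langle\mathbf u_y,\mathbf v_y\rangle\le1$. The *bias* is the probability of acceptance minus that of rejection. It equals $\mu$ in the first branch of step 2, and $2\mu/\kappa-\langle\bar{\mathbf u},\bar{\mathbf v}\rangle$ in the second. The overall bias is therefore

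$$\frac\mu\kappa+\frac12\big(\mu-\langle\bar{\mathbf u},\bar{\mathbf v}\rangle\big).$$

Moreover,

$$\begin{aligned}
\mu-\langle\bar{\mathbf u},\bar{\mathbf v}\rangle
&=\frac1\kappa\sum_{y\in Q}\langle\mathbf u_y-\bar{\mathbf u},\mathbf v_y-\bar{\mathbf v}\rangle\\
&\le\frac1{2\kappa}\sum_{y\in Q}\big(\|\mathbf u_y-\bar{\mathbf u}\|^2+\|\mathbf v_y-\bar{\mathbf v}\|^2\big)
=1-\frac{\|\bar{\mathbf u}\|^2+\|\bar{\mathbf v}\|^2}{2}.
\end{aligned}$$

The acceptance probability given $C$ is thus at most

$$\frac34+\frac1{2\kappa}-\frac{\|\bar{\mathbf u}\|^2+\|\bar{\mathbf v}\|^2}{8}.$$

The sizes $\kappa=2$ and $\kappa=4$ are equally likely, which gives the bound. When $\mathbf u=\mathbf v$, every inequality above is an equality. ∎

We can now prove the main result.

**Theorem 1.** *$\oplus\mathrm{MIP}^*=\mathrm{PSPACE}$. More precisely, every $L\in\mathrm{PSPACE}$ has an XOR proof system with completeness $15/16$ and soundness $15/16-1/\mathrm{poly}(n)$, in which the honest provers are classical and deterministic.*

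*Proof.* The inclusion $\oplus\mathrm{MIP}^*\subseteq\mathrm{PSPACE}$ follows from Proposition 3.2(a) and (b). For the converse, we use Algorithm 1.

Let $w\in L$ and let $X$ be an exact cover. Both provers answer $X_y$ to a variable $y$, and $1$ to $\top$. This corresponds to equal one-dimensional vectors $\pm1$ whose average over every $Q_C$ is zero. By Lemma 7.1, the verifier accepts with probability $15/16$.

Let $w\notin L$ and let $\mathbf u,\mathbf v$ be any families of unit vectors. Define

$$X_y=\frac{1+\langle\mathbf u_y,\mathbf u_\top\rangle}{2}\ \ge0 .$$

For cells of either size,

$$e_X(C)=\frac12\Big\langle\sum_{y\in Q_C}\mathbf u_y,\ \mathbf u_\top\Big\rangle .$$

Indeed, when $|C|=3$, the extra term $\langle\mathbf u_\top,\mathbf u_\top\rangle=1$ supplies the required constant. It follows that $|e_X(C)|\le2\|\bar{\mathbf u}_C\|$.

By Proposition 6.3(5) and Jensen's inequality, $\mathbb E_C\|\bar{\mathbf u}_C\|^2\ge\eta^2/4$. The same argument applies to $\mathbf v$. Lemma 7.1 now gives

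$$\mathrm{val}(\mathbf u,\mathbf v)\le\frac{15}{16}-\frac{\eta^2}{16}.$$

By (1), this bounds every entangled strategy. ∎

The proof also applies to the Max-Cut relaxation of Goemans and Williamson [6]. For a distribution over pairs of vertices, with loops allowed, that relaxation maximizes $\mathbb E\,(1-\langle\mathbf u_y,\mathbf u_{y'}\rangle)/2$ over unit vectors.

**Corollary 7.2.** *Given a circuit that samples a pair of vertices, it is PSPACE-hard to distinguish the following cases: some cut separates the pair with probability $1/4$, or the relaxation has value at most $1/4-1/\mathrm{poly}$.*

*Proof.* The questions of Algorithm 1 coincide with probability $11/16$. Hence $\mathrm{val}(\mathbf u,\mathbf u)$ equals $11/16$ plus the objective of the relaxation. Apply the two bounds from the proof of Theorem 1. ∎

## 8. Using Cover Systems with Other Provers

For a variable $y$, let $d_y\in\{1,2,3\}$ be the number of cells that contain it. Both protocols in this section test whether the cells can be covered uniformly.

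### 8.1. A Proof of One Qutrit

The verifier and the prover share $k$ EPR pairs. The verifier's halves form a register $\mathsf C$, whose basis states are the cells. The prover sends a qutrit $\mathsf M$, whose basis states are the ports. By the unitary equivalence of purifications, the states $\rho$ that the prover can produce on $\mathsf{CM}$ are exactly those with $\mathrm{Tr}_{\mathsf M}\,\rho=2^{-k}I$.

Define

$$|\phi_y\rangle=d_y^{-1/2}\sum_{(C,j):\ y\text{ has port }j\text{ in }C}|C,j\rangle,\qquad \Pi=\sum_y|\phi_y\rangle\langle\phi_y| .$$

These vectors have disjoint supports, so $\Pi$ is a projector. The verifier measures $\{\Pi,I-\Pi\}$ and accepts on the first outcome.

This measurement is efficient. The verifier first rejects if $j$ is not a port of $C$. It then maps $|C,j\rangle$ to $|y,j\rangle$, which is reversible in polynomial time by Proposition 6.3(2) and (3). Finally, it tests whether $\mathsf M$ is the uniform superposition of the ports of $y$. We allow these finitely many qutrit measurements as exact operations. Any standard universal gate set implements them with exponentially small error.

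**Theorem 2.** *Every $L\in\mathrm{PSPACE}$ has an EPR system with completeness $1$ and soundness $1-1/\mathrm{poly}(n)$, in which the prover sends one qutrit. Consequently, $\text{qq-QAM}=\mathrm{PSPACE}$.*

*Proof.* Let $X$ be an exact cover, and put

$$\rho=2^{-k}\sum_y d_yX_y\,|\phi_y\rangle\langle\phi_y| .$$

The occurrences of $y$ have distinct ports, so

$$\mathrm{Tr}_{\mathsf M}|\phi_y\rangle\langle\phi_y|=d_y^{-1}\sum_{C\ni y}|C\rangle\langle C|.$$

Hence $\mathrm{Tr}_{\mathsf M}\,\rho=2^{-k}I$. The prover can therefore produce $\rho$, and it is accepted with certainty.

Let $w\notin L$, and suppose that the prover produces $\rho$ with $\mathrm{Tr}(\Pi\rho)=1-\varepsilon$. Write

$$\rho-\Pi\rho\Pi=(I-\Pi)\rho+\Pi\rho(I-\Pi).$$

By the Cauchy–Schwarz inequality, each term on the right has trace norm at most $\sqrt\varepsilon$.

Put $X_y=2^k\langle\phi_y|\rho|\phi_y\rangle/d_y\ge0$. Measuring $\mathsf C$ gives the cell $C$ weight $2^{-k}$ under $\rho$, and weight $2^{-k}\sum_{y\in C}X_y$ under $\Pi\rho\Pi$. Measurement does not increase the trace norm of a Hermitian operator, so

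$$\eta\le\mathbb E_C|e_X(C)|\le2\sqrt\varepsilon .$$

Thus $\varepsilon\ge\eta^2/4$.

By Proposition 3.2(c), running $\lceil 8n/\eta^2\rceil$ copies in parallel reduces the soundness to $e^{-2n}$, and the result is still an EPR system. So $\mathrm{PSPACE}\subseteq\text{qq-QAM}$. Proposition 3.2(b) gives the reverse inclusion. ∎

### 8.2. A One-Sided Refereed Game

The last protocol is itself a game with one-sided information. The yes-prover chooses a hidden state, and the no-prover sees only a noisy observation of it.

**Theorem 3.** *$\mathrm{DIP}(1,2)=\mathrm{PSPACE}$, and one bit from the no-prover suffices.*

*Proof.* By Proposition 3.2(d), it remains to give a protocol for $L\in\mathrm{PSPACE}$.

The yes-prover sends a variable $y$, and the verifier rejects an invalid name. The verifier then tosses a private coin. On heads it sends the no-prover a uniformly random cell. On tails it sends a uniformly random cell containing $y$. The no-prover guesses the coin, and the verifier accepts if the guess is wrong. Fair coins implement this sampling with an error far smaller than $\eta$.

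Suppose that $y$ has distribution $\pi$, and put $X_y=2^k\pi(y)/d_y$. On tails, the cell $C$ has probability $2^{-k}\sum_{y\in C}X_y$. The best guess is therefore correct with probability

$$\frac12+\frac14\,\mathbb E_C|e_X(C)| .$$

If $w\in L$, take an exact cover $X$. Then $\pi(y)=2^{-k}d_yX_y$ is a probability distribution, and it guarantees acceptance with probability $1/2$.

If $w\notin L$, every $\pi$ admits a guess that is correct with probability at least $1/2+\eta/4$. By the minimax theorem, one strategy of the no-prover achieves this against every $\pi$. The acceptance probability is then at most $1/2-\eta/4$. ∎

## 9. Conclusions

We showed that entangled XOR proof systems with inverse-polynomial gap capture exactly PSPACE. The argument never reconstructs a strategy for the sum-check protocol. It extracts beliefs stage by stage and uses α-vectors to bound what the provers can gain from disagreement between them. The same bound shows that one qutrit, or one hidden message followed by a one-bit guess, is enough to verify PSPACE.

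Two questions remain. First, we do not determine the power of XOR systems with a constant gap. Repetition followed by a majority vote leaves the XOR format, so it does not extend Theorem 1 to that case. Second, we do not know whether the qutrit in Theorem 2 can be replaced by a qubit. The analogous refinement of many-prover bounds in [2] suggests that the size of the answers deserves separate study.

## Appendix A. Proofs

**Proof of Lemma 4.1.** Each occurrence of a variable contributes at most one to its degree in $f_0$. A linearization reduces one degree to at most one and increases no other. Each quantifier is applied to a multilinear polynomial, so its output has degree at most two in each variable.

On Boolean points, $f_0$ equals $\varphi$, linearizations change nothing, and the two quantifier rules compute conjunction and disjunction. After $\mathsf Q_j$ is applied, the polynomial does not depend on $x_j$, and later steps preserve this. Hence $f_D$ is constant and equals the truth value of $\Phi$. ∎

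**Proof of Proposition 6.3.** We start from the system of Lemma 6.2.

Each of its cells has at most $2q^4$ variables and at least two. The lower bound is immediate for $N$, $M$ and $A$. The cell $B(x)$ contains the $q^2$ variables with $p(0)=p(1)=1$. Each variable lies in at least one cell and in at most $q^2+2q\le2q^2$ cells. The variables of a cell, and the cells of a variable, can be listed in polynomial time by enumerating $P$, the points of a line and the values $v$.

*Step 1: shortening cells.* For a cell $\{y_1,\dots,y_K\}$, introduce fresh variables $\sigma_j,\bar\sigma_j$ for $1\le j<K$. Replace the cell by

$$\{\sigma_{j-1},y_j,\bar\sigma_j\}\quad(1\le j\le K),\qquad\{\sigma_j,\bar\sigma_j\}\quad(1\le j<K),$$

where $\sigma_0$ and $\bar\sigma_K$ are omitted. All new cells have two or three variables.

An exact cover extends by giving $\sigma_j$ the value $X_{y_1}+\dots+X_{y_j}$ and $\bar\sigma_j$ the complementary value. Conversely, for any assignment, the error $e_X$ of the old cell equals the sum of the errors of the first family minus the sum of the errors of the second. Restricting an assignment to the old variables therefore does not increase $\mathrm{Err}$.

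*Step 2: assigning ports.* Number the variables of each cell by distinct ports. Suppose that $y$ lies in the cells $C_1,\dots,C_R$, where $R\le2q^2$. Replace it by copies $y^1,\dots,y^R$, with $y^j$ taking the place and port of $y$ in $C_j$. For $j<R$, add a variable $z^j$ and the *link cells* $\{y^j,z^j\}$ and $\{z^j,y^{j+1}\}$.

Each copy lies in at most two link cells and uses its two remaining ports there. Suppose that $y^j$ has port $r$ in the first of these link cells, and $y^{j+1}$ has port $r'$ in the second. Give $z^j$ the least port $r''\ne r$ in the first cell, and the least port outside $\{r',r''\}$ in the second. This establishes property 2.

An exact cover extends by giving all copies the value $X_y$ and each $z^j$ the value $1-X_y$. Conversely, given an assignment to the new variables, set $X_y=X_{y^1}$. The difference $X_{y^j}-X_{y^{j+1}}$ is the difference of the errors of two link cells. So $|X_{y^j}-X_y|$ is at most the total absolute error of the link cells of $y$. Summing over the at most $2q^2$ occurrences of each variable shows that the old value of $\mathrm{Err}$ is at most $2q^2$ times the new one.

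*Step 3: padding.* Name each line in direction $i$ by its point with $x_i=0$. Every cell constructed so far is then named by a point of $\mathbb F^m$ and a tag of $d=O(\log n)$ bits, where $d$ depends only on $n$.

Index the final cells by a point, a tag and a size in $\{2,3\}$. If the point and tag name a cell of that size, use that cell. Otherwise use a filler cell consisting of that many fresh variables with distinct ports. Filler cells can be covered exactly, and they add non-negative terms to $\mathrm{Err}$.

There are now $2^k=2^{d+1}q^m$ cells, and half of them have each size. Every step was local and computable in polynomial time, so properties 1–4 hold. If $w\notin L$, Lemma 6.2 and Steps 1 and 2 give $\mathrm{Err}(X)\ge q^{m-3}/4$ for every $X\ge0$. Property 5 follows with

$$\eta=\frac1{2^{d+3}q^3}=\frac1{\mathrm{poly}(n)} .\qquad∎$$
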